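\documentclass[11pt]{amsart}

\usepackage[a4paper,hmargin=3.3cm,vmargin=3.8cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\B{\mathbb{B}}
\newcommand\CP{\mathbb{CP}}
\newcommand\II{\mathrm{II}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Ecal{\mathcal{E}}
\newcommand\dist{\mathrm{dist}}

\begin{document}

\thispagestyle{empty}

\begin{center}
{\bf\LARGE Complete complex submanifolds of bounded curvature and low codimension in projective space are algebraic}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
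\end{center}

\vspace*{5mm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We prove that a complete immersed complex submanifold of $\CP^N$ of dimension greater than $N/2$ is compact and embedded, hence algebraic, as soon as its scalar curvature has a lower bound, of any sign. Consequently $\CP^N$ contains no nontrivial lamination of such a dimension, whatever its transverse regularity, and holomorphic foliations of such a dimension have no exceptional minimal sets. A similar result holds in compact Hermitian symmetric spaces.

We also return to Yang's question on complete submanifolds of negative curvature in Euclidean space. We show that $\C^N$ contains a complete $n$-dimensional complex submanifold with negatively pinched holomorphic sectional curvature if and only if $N\ge 3n$. For the bisectional curvature the threshold is $4n-1$.

\smallskip

\noindent{\bf Keywords}\hspace*{0.1cm}
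complete complex submanifold, bounded curvature, lamination, holomorphic foliation, minimal set, Levi-flat hypersurface, holomorphic sectional curvature.

\smallskip

\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm}
53C40, 53C55, 32M25, 32V40, 32Q05.
}
\end{quote}


\section{Introduction and main results}\label{sec:intro}

In 1977 Yang \cite{Yang1,Yang2} raised two questions about complete complex submanifolds of $\C^N$. The first was whether their holomorphic sectional curvature can stay below a negative constant, and the second whether they can be bounded. He ruled out the first possibility for hypersurfaces, and observed that a bounded example in $\C^N$ gives a negatively curved one in $\C^{2N}$. The second question has since received a very strong positive answer. After the curves found by Jones \cite{Jones} and by Alarc\'on and L\'opez \cite{AL}, Globevnik \cite{Globevnik} constructed complete closed complex hypersurfaces in the unit ball $\B_N$ for all $N\ge2$. Alarc\'on \cite{Alarcon} then showed that $\B_N$ carries nonsingular holomorphic foliations with complete leaves in every codimension; see \cite{Survey} for a survey. Thus completeness alone is a flexible condition, even in codimension one and even when it is imposed on all the leaves of a foliation.

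By Omori's maximum principle \cite{Omori}, all these bounded examples have unbounded curvature. In contrast, the leaves of a nonsingular foliation which fill a \emph{compact} set are complete and have bounded curvature. Such compact sets cannot exist in $\C^N$. Whether they can exist in projective space is the minimal set problem, which goes back to Camacho, Lins Neto, and Sad \cite{CLS}. Its variants ask for laminations and for Levi-flat hypersurfaces in $\CP^N$.

Our aim is to find out how much of the flexibility of complete submanifolds survives a curvature bound. In low codimension none of it does:
\begin{quote}
\emph{a complete complex hypersurface of $\CP^N$, $N\ge3$, whose curvature is bounded from below is a smooth algebraic hypersurface.}
\end{quote}
Throughout the paper, a \emph{complex submanifold} is a holomorphic immersion of a connected complex manifold, endowed with the induced metric. It is not assumed to be injective or proper. The space $\CP^N$ carries the Fubini--Study metric. The following is the projective case of our first main result, Theorem \ref{th:MR}.

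\begin{theorem}\label{th:proj}
Let $F\colon M\to\CP^N$ be a complete complex submanifold of dimension $n$, where $N/2<n<N$. If the scalar curvature of $M$ is bounded from below, then $M$ is compact and $F$ is an embedding onto an algebraic submanifold.
\end{theorem}

The lower bound may be as negative as one likes. It cannot be omitted: the Euclidean and Fubini--Study metrics are comparable on $\B_N\subset\CP^N$, so the leaves of the foliations in \cite{Alarcon} are complete and noncompact submanifolds of $\CP^N$. The condition $2n>N$ is sharp as well. Indeed, an abelian variety of dimension $n$ can be immersed in $\CP^{2n}$ by generic projection, and its universal covering is then complete, noncompact, and of bounded curvature.

Since Theorem \ref{th:proj} concerns a single leaf, it applies to laminations which are merely continuous in the transverse direction (see Definition \ref{def:lam}).

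\begin{corollary}\label{co:lam}
If $N/2<n<N$, then every compact subset of $\CP^N$ which is laminated by complex manifolds of dimension $n$ consists of a single algebraic leaf. In particular, for $N\ge3$ no compact topological real hypersurface of $\CP^N$ is laminated by complex hypersurfaces.
\end{corollary}

For foliations even the algebraic leaf is excluded. This solves the minimal set problem in all dimensions above the middle one.

\begin{corollary}\label{co:fol}
If $N/2<n<N$, then no leaf of a nonsingular $n$-dimensional holomorphic foliation of an open set $\Omega\subset\CP^N$ is relatively compact in $\Omega$. In particular, every leaf of a singular $n$-dimensional holomorphic foliation of $\CP^N$ accumulates on the singular set.
\end{corollary}

In codimension one, Lins Neto \cite{LinsNeto} proved the last assertion of Corollary \ref{co:fol}, as well as the nonexistence of real analytic Levi-flat hypersurfaces in $\CP^N$ for $N\ge3$. The latter was extended to smooth hypersurfaces by Siu \cite{Siu}, and to Lipschitz ones by Cao and Shaw \cite{CaoShaw}. Levi-flat submanifolds of higher codimension, also in Hermitian symmetric spaces, were treated by Ni and Wolfson \cite{NiWolfson} in the real analytic case and by Brinkschulte \cite{Brinkschulte} in the smooth case. For transversely Lipschitz laminations of low codimension, Kaufmann \cite{Kaufmann} showed that all directed positive closed currents come from compact leaves. These results need an ambient foliation or some transverse regularity, and to our knowledge Corollary \ref{co:lam} is new even for laminations by hypersurfaces. When $M$ is assumed to be compact, Theorem \ref{th:proj} is a theorem of Fulton and Hansen \cite{FH}; the point here is that compactness is a conclusion.

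In Euclidean space there are many transcendental complete submanifolds of bounded curvature, for instance the lifts of compact submanifolds of tori. The question there is Yang's first one: how large must the codimension be for the curvature to stay away from zero? Hypersurfaces were excluded by Yang \cite{Yang2} and by Sasaki and Shiga (see \cite{Shiga}), and we know of no earlier obstruction in higher codimension other than the pointwise algebraic ones. We say that a curvature is \emph{negatively pinched} if it lies between two negative constants. Our second main result gives the exact answer in this case.

\begin{theorem}\label{th:pinched}
Let $1\le n<N$.
\begin{itemize}
\item[\rm (i)] There is a complete $n$-dimensional complex submanifold of $\C^N$ with negatively pinched holomorphic sectional curvature if and only if $N\ge 3n$.
\smallskip
\item[\rm (ii)] There is one with negatively pinched holomorphic bisectional curvature if and only if $N\ge 4n-1$.
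\end{itemize}
In both cases the examples can be chosen properly embedded.
\end{theorem}

What is new in Theorem \ref{th:pinched} is the necessity. The numbers $3n$ and $4n-1$ appear as sufficient conditions in Mohsen's construction \cite{Mohsen} of compact negatively curved submanifolds of projective manifolds. Without the lower curvature bound the thresholds are smaller in general, precisely because of the hypersurfaces in \cite{Globevnik,Alarcon}. In Section \ref{sec:onesided} we show that the least dimension in Yang's question as he posed it, with only an upper bound, is either $2n+1$ or $2n+2$.

Two borderline cases are not settled here. One is the choice between these two values when $n\ge2$. The other is the existence of nontrivial laminations when $2n=N$, which includes the original minimal set problem in $\CP^2$.

\smallskip
\noindent{\bf Method of proof.}
Theorem \ref{th:proj} is proved in Section \ref{sec:proof}. If $M$ is not compact, then two points which are far apart in $M$ come very close in $\CP^N$. We deform the short segment between them to a constant path, keeping its ends on $M$. Since the curvature is bounded, the energy of the path must exceed a definite level on the way. This suggests a mountain pass, that is, a geodesic orthogonal to $M$ of index at most one. But when $2n>N$ every such geodesic has index at least two.

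The index estimate is due to Frankel \cite{Frankel}, Schoen and Wolfson \cite{SW}, and Kim and Wolfson \cite{KW}. It has been used, through Morse theory, to prove connectedness theorems for compact submanifolds; see also \cite{FMR}. In our situation the Palais--Smale condition may fail, and the mountain pass need not exist. We replace it by an elementary deformation, Lemma \ref{lem:ML}, which only needs the index estimate for the local limits of $M$. Second order information on noncompact minimax sequences was studied, in a different setting, by Fang and Ghoussoub \cite{FG}.

Theorem \ref{th:pinched} is proved in Section \ref{sec:pinched}. We pass to a local limit on which the curvature attains its supremum, and apply the maximum principle on a level set of the second derivative of the limit.


\section{Preliminaries}\label{sec:prelim}

Let $X$ be a K\"ahler manifold of dimension $N$, with complex structure $J$ and curvature tensor $R$. We write $B_X(v,w)=R(v,Jv,Jw,w)$ and $H_X(v)=B_X(v,v)$. For unit vectors these are the holomorphic bisectional and the holomorphic sectional curvature. The second fundamental form $\II$ of a complex submanifold $F\colon M\to X$ is symmetric and complex bilinear, and the Gauss equation reads
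\begin{equation}\label{eq:Gauss}
	B_M(v,w)=B_X(v,w)-2|\II(v,w)|^2.
\end{equation}
Suppose that $X$ is compact or $X=\C^N$. By \eqref{eq:Gauss} and polarization, $\II$ is bounded if and only if the scalar curvature of $M$ is bounded from below, and if and only if $H_M$ is bounded from below on unit vectors. We then say that $M$ has \emph{bounded curvature}. We always assume that $1\le n=\dim M<N$.

\subsection{Uniform charts}\label{ss:charts}
The following standard fact is the only way in which bounded curvature enters our proofs.

\begin{lemma}\label{lem:charts}
Let $X$ be a compact K\"ahler manifold or $\C^N$, and let $F\colon M\to X$ be a complete complex submanifold of bounded curvature. There are a constant $C\ge1$ and holomorphic maps $\chi_x\colon\B_n\to M$ with $\chi_x(0)=x$ $(x\in M)$ satisfying the following conditions.
\begin{itemize}
\item[\rm (i)] For all $z,z'\in\B_n$, the maps $G_x=F\circ\chi_x$ satisfy
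\[
	C^{-1}|z-z'|\le\dist_X(G_x(z),G_x(z'))\le C|z-z'|.
\]
\item[\rm (ii)] If $\dist_M(x,y)<1/C$, then $\dist_M(x,y)\le C^2\,\dist_X(F(x),F(y))$.
\end{itemize}
\end{lemma}

\begin{proof}
Every point of $X$ is the center of a holomorphic coordinate ball of fixed radius in which the distance is uniformly comparable to the Euclidean one and the Christoffel symbols are uniformly bounded. Take such coordinates at $F(x)$, rotated so that the tangent plane of $M$ at $x$ is $\C^n\times\{0\}$. Let $\pi$ be the projection onto this plane.

The Euclidean second fundamental form of $F$ in these coordinates is uniformly bounded, so the tangent plane turns at bounded speed along unit speed paths in $M$. Hence there is $r_0>0$, independent of $x$, such that $F$ maps the closed geodesic ball $D$ of radius $r_0$ about $x$ into the chart, with tangent planes of slope at most $1$. On $D$ the map $\pi\circ F$ is a local biholomorphism which shrinks lengths by at most a fixed factor. Since $M$ is complete, $D$ is compact. Therefore the radii of a ball $r\B_n$, with $r>0$ independent of $x$, lift to paths in $D$ starting at $x$. The lifts define a holomorphic map $\psi\colon r\B_n\to M$ with $F(\psi(z))=(z,g(z))$ and $\|dg\|\le1$. The maps $\chi_x(z)=\psi(rz)$ satisfy (i).

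By (i), $\chi_x$ is biholomorphic onto its image and distorts lengths by a factor of at most $C$. So every path of length less than $1/C$ starting at $x$ stays in this image. If $\dist_M(x,y)<1/C$, we can thus write $y=\chi_x(z)$, and
$\dist_M(x,y)\le C|z|\le C^2\dist_X(F(x),F(y))$.
\end{proof}

By the Arzel\`a--Ascoli theorem, every sequence $G_{x_j}$ has a subsequence which converges on compact subsets of $\B_n$, together with all derivatives. (If $X=\C^N$ we first translate so that $G_{x_j}(0)=0$.) The limit $G$ satisfies (i), so it is a holomorphic embedding. We call $G(\B_n)$ a \emph{local limit} of $M$.

\subsection{Geodesics between complex submanifolds}\label{ss:index}
Assume that $B_X\ge0$. For each $v\neq0$ the function $w\mapsto B_X(v,w)$ is a nonnegative Hermitian form. The least rank of these forms is the \emph{complex positivity} $\ell(X)$. We have $\ell(\CP^N)=N$. The symmetric metric on the Grassmannian of $k$-planes in $\C^m$ has $\ell=m-1$, and the one on the quadric of dimension $N\ge3$ has $\ell=N-1$; see \cite{KW}. If $X$ is compact and $\ell(X)\ge1$, then the Ricci curvature is positive, and so $X$ is simply connected by Kobayashi's theorem \cite{Kobayashi}.

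Let $\Ecal(\gamma)=\int_0^1|\dot\gamma|^2dt$ denote the energy of a path $\gamma\colon[0,1]\to X$. We recall, with its proof, the case of the index estimate in \cite{Frankel,SW,KW} that we need.

\begin{lemma}\label{lem:index}
Assume that $B_X\ge0$. Let $S_0,S_1\subset X$ be locally closed complex submanifolds of codimension $q\ge1$, where $2q<\ell(X)$. Let $\gamma\colon[0,1]\to X$ be a nonconstant geodesic from $S_0$ to $S_1$ which is orthogonal to both. Then there is a smooth family of paths $\gamma_s$ from $S_0$ to $S_1$, defined for $s\in\R^2$ near $0$, such that $\gamma_0=\gamma$ and the function $s\mapsto\Ecal(\gamma_s)$ has a critical point with negative definite Hessian at $s=0$.
\end{lemma}

\begin{proof}
The parallel vector fields along $\gamma$ which are orthogonal to $\dot\gamma$ and $J\dot\gamma$ form a complex vector space of dimension $N-1$. Those tangent to $S_0$ at $t=0$ form a complex subspace of dimension $N-q$, and so do those tangent to $S_1$ at $t=1$. The intersection of these subspaces has dimension at least $N-2q+1$. On it, the nonnegative Hermitian form
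\[
	h(V)=\int_0^1B_X(\dot\gamma,V)\,dt
\]
has a kernel of dimension at most $N-\ell(X)$. Since $\ell(X)-2q+1\ge2$, the form $h$ is positive definite on a complex $2$-dimensional subspace $W$ of the intersection.

For $V\in W$ the second variation of $\frac12\Ecal$, among paths from $S_0$ to $S_1$, is
\[
	I(V)=-\int_0^1R(V,\dot\gamma,\dot\gamma,V)\,dt
	+\langle\II_{S_1}(V,V),\dot\gamma(1)\rangle-\langle\II_{S_0}(V,V),\dot\gamma(0)\rangle.
\]
The boundary terms change sign when $V$ is replaced by $JV$. By the Bianchi identity, we get $I(V)+I(JV)=-h(V)$. So $I$ takes negative values on every complex line in $W$. Every real $3$-dimensional subspace of $W$ contains a complex line, so $I$ is not nonnegative on any such subspace. Hence $I$ is negative definite on a real $2$-plane in $W$. Any two-parameter variation with ends on $S_0$ and $S_1$ whose variation fields span this plane has the required property.
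\end{proof}

\subsection{Laminations}\label{ss:lam}

\begin{definition}\label{def:lam}
A nonempty compact set $\Lcal\subset X$ is \emph{laminated} by complex manifolds of dimension $n$ if it is a disjoint union of injectively immersed $n$-dimensional complex submanifolds, called leaves, with the following property. Every point has an open neighborhood in $\Lcal$ which is the image of a homeomorphism $\Psi$ defined on $\B_n\times T$, for some topological space $T$, such that each $\Psi(\cdot,t)$ is a holomorphic embedding onto an open subset of a leaf.
\end{definition}

By the Cauchy estimates, the derivatives of $\Psi(\cdot,t)$ depend continuously on $t$. Moreover, $\Lcal$ is covered by finitely many sets $\Psi(\frac12\overline\B_n\times T')$ with $T'\subset T$ compact. It follows that the second fundamental form of the leaves is bounded, and that their closed geodesic balls of some fixed radius are compact. Thus \emph{every leaf is complete and has bounded curvature}.


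\section{Proof of Theorem \ref{th:proj}}\label{sec:proof}

We prove Theorem \ref{th:proj} in the following more general form, which also applies to the other compact Hermitian symmetric spaces.

\begin{theorem}\label{th:MR}
Let $X$ be a compact connected K\"ahler manifold with $B_X\ge0$, and let $q\ge1$ be an integer with $2q<\ell(X)$.
\begin{itemize}
\item[\rm (i)] If $F\colon M\to X$ is a complete complex submanifold of codimension $q$ and bounded curvature, then $M$ is compact and $F$ is an embedding.
\smallskip
\item[\rm (ii)] A compact subset of $X$ which is laminated by complex manifolds of codimension $q$ consists of a single compact leaf.
\end{itemize}
\end{theorem}

The main step is to exclude mountain passes without assuming any compactness of the underlying manifold. Let $U$ denote the open unit ball in $\R^m$.

\begin{lemma}\label{lem:ML}
Let $P$ be a Riemannian manifold of dimension $m$, let $E\colon P\to\R$ be a smooth function, and let $c$ be a point of an open interval $I\subset\R$. Assume that for each $p\in E^{-1}(I)$ there is a smooth embedding $\theta_p\colon\overline U\to P$, with $\theta_p(0)=p$, such that the following conditions hold.
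\begin{itemize}
\item[\rm (a)] There is $A\ge1$, independent of $p$, with $A^{-1}|\xi|\le|d\theta_p(\xi)|\le A|\xi|$ for all tangent vectors $\xi$.
\smallskip
\item[\rm (b)] Every sequence of functions $E\circ\theta_{p_j}$ has a subsequence converging in $C^2(\overline U)$ to a function $\phi$ such that either $d\phi_0\neq0$, or the Hessian of $\phi$ at $0$ is negative definite on a $2$-plane.
\end{itemize}
Then there is $\eta>0$ such that any two points of $\{E<c\}$ which are joined by a path in $\{E<c+\eta\}$ are also joined by a path in $\{E<c\}$.
\end{lemma}

\begin{proof}
We first show that two nearby points can always be moved downhill in a common direction.

\begin{claim}\label{cl:common}
There is $\sigma\in(0,\frac12)$ such that each function $\phi=E\circ\theta_p$ has the following properties. We have $|d\phi|\le1/\sigma$ on $U$, and for any $w,w'\in\sigma U$ there is a unit vector $\xi$ with
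\[
	\phi(w+s\xi)\le\phi(w)-\sigma s^2\quad\text{and}\quad
	\phi(w'+s\xi)\le\phi(w')-\sigma s^2\qquad(0\le s\le\sigma).
\]
\end{claim}

\begin{proof}
If a function has these properties for some $\sigma$, then it has them for all smaller ones. So, if the claim is false, there are functions $\phi_j=E\circ\theta_{p_j}$ which fail to have them for any $\sigma\ge1/j$. By (b) we may assume that $\phi_j\to\phi$ in $C^2(\overline U)$. In particular, the differentials $d\phi_j$ are uniformly bounded.

Suppose that $d\phi_0\ne0$. Then there are a unit vector $\xi$ and a small $\sigma>0$ such that $d\phi_j(\xi)\le-\sigma$ on $2\sigma U$ for all large $j$. This $\xi$ works for all $w,w'\in\sigma U$.

Otherwise there are a $2$-plane $\Pi$ and a small $\sigma>0$ such that, for all large $j$, the Hessian of $\phi_j$ is at most $-2\sigma$ on the unit vectors of $\Pi$ at every point of $2\sigma U$. Given $w,w'\in\sigma U$, choose a unit vector $\xi\in\Pi$ with $(d\phi_j)_w(\xi)=0$; this is possible since $\dim\Pi=2$. Changing its sign if necessary, we also have $(d\phi_j)_{w'}(\xi)\le0$. Taylor's formula gives both inequalities.

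In either case $\phi_j$ has the stated properties with a fixed $\sigma$ for all large $j$, which is a contradiction.
\end{proof}

Set $\rho=\sigma^4/2$ and $\delta=\rho/(2A)$. Choose $\eta>0$ with $2\eta\le\sigma(\delta/A)^2$ and $[c-\eta,c+\eta]\subset I$. Every point $p\in E^{-1}(I)$ has the following two properties.
\begin{itemize}
\item[\rm (A)] There is a point $p^*$ with $\dist_P(p,p^*)\le\delta$ and $E(p^*)\le E(p)-2\eta$.
\smallskip
\item[\rm (B)] Any two points $p',p''$ at distance less than $2\delta$ from $p$ are joined by a path on which $E\le\max\{E(p'),E(p'')\}$.
\end{itemize}
For (A), apply the claim with $w=w'=0$ and take $p^*=\theta_p(\delta\xi/A)$. For (B), note that by (a) the set $\theta_p(\rho U)$ contains all points at distance less than $\rho/A=2\delta$ from $p$. Write $p'=\theta_p(w)$ and $p''=\theta_p(w')$ with $w,w'\in\rho U$, let $\xi$ be given by the claim, and consider the polygonal path with vertices
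\[
	w,\qquad w+\sigma\xi,\qquad w'+\sigma\xi,\qquad w'.
\]
The function $\phi=E\circ\theta_p$ is at most $\phi(w)$ on the first side and at most $\phi(w')$ on the third. On the second side we have
\[
	\phi\le\phi(w+\sigma\xi)+\frac{|w-w'|}{\sigma}\le\phi(w)-\sigma^3+\frac{2\rho}{\sigma}=\phi(w).
\]
This proves (B).

Now take a path in $\{E<c+\eta\}$ with endpoints in $\{E<c\}$. Choose $c'\in[c-\eta,c)$ such that $E\le c'$ at both endpoints. Divide the path by points $p_0,\ldots,p_r$, the first and last being its endpoints, into arcs of diameter less than $\delta$ on which $E$ oscillates by less than $c-c'$. If $E(p_i)\le c'$, set $p_i^*=p_i$. Otherwise $E(p_i)\in I$, and we take $p_i^*$ from (A). In both cases $E(p_i^*)\le c'$, and the endpoints have not moved.

It remains to join $p_i^*$ to $p_{i+1}^*$ in $\{E<c\}$. If $E\le c'$ at both $p_i$ and $p_{i+1}$, the original arc does this. If $E>c'$ at one of them, then $p_i^*$ and $p_{i+1}^*$ are at distance less than $2\delta$ from that point, and (B) joins them in $\{E\le c'\}$.
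\end{proof}

\begin{proof}[Proof of Theorem \ref{th:MR}]
Let $F\colon M\to X$ be as in (i), and let $C$ and $\chi_x$ be given by Lemma \ref{lem:charts}. Set $\epsilon=1/(2C)$ and $\epsilon'=\epsilon/C^2$. Part (ii) of that lemma gives
\begin{equation}\label{eq:barrier}
	\dist_M(x,y)=\epsilon\quad\Longrightarrow\quad\dist_X(F(x),F(y))\ge\epsilon'.
\end{equation}
We shall prove that
\begin{equation}\label{eq:goal}
	\dist_X(F(x),F(y))<\epsilon'\quad\Longrightarrow\quad\dist_M(x,y)<\epsilon.
\end{equation}
Fix $x_0,y_0\in M$ with $\dist_X(F(x_0),F(y_0))<\epsilon'$.

\smallskip
\noindent{\em Step 1: The space of broken geodesics.}
Choose a smooth path $y_\tau$ in $M$, $0\le\tau\le1$, from $y_0$ to $y_1=x_0$. Since $X$ is simply connected, there is a Lipschitz map $\Gamma\colon[0,1]^2\to X$ such that $\Gamma(0,\cdot)$ is a minimizing geodesic from $F(x_0)$ to $F(y_0)$, and
\[
	\Gamma(1,\cdot)\equiv F(x_0),\qquad\Gamma(\tau,0)=F(x_0),\qquad\Gamma(\tau,1)=F(y_\tau).
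\]
Let $L$ be a Lipschitz constant for $\Gamma$, and let $\iota$ be the injectivity radius of $X$. Fix an integer $k\ge2$ with $k\iota^2>L^2+2$. For a point $p=(x,u_1,\ldots,u_{k-1},y)$ of the Riemannian product $M\times X^{k-1}\times M$, put $u_0=F(x)$, $u_k=F(y)$, and
\[
	E(p)=k\sum_{i=1}^k\dist_X(u_{i-1},u_i)^2.
\]
The function $E$ is Lipschitz, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
	\dist_X(F(x),F(y))^2\le E(p).
\end{equation}
On the open set $P=\{E<k\iota^2\}$ consecutive points $u_i$ are at distance less than $\iota$. So $E$ is smooth on $P$, and $E(p)$ is the energy of the broken geodesic which passes through $u_i$ at time $i/k$.

The points
\[
	p_\tau=\big(x_0,\Gamma(\tau,\tfrac1k),\ldots,\Gamma(\tau,\tfrac{k-1}k),y_\tau\big),\qquad0\le\tau\le1,
\]
form a path in $\{E\le L^2\}\subset P$, with $E(p_0)<(\epsilon')^2$ and $E(p_1)=0$. Let $c\le L^2$ be the infimum, over all paths in $P$ from $p_0$ to $p_1$, of the maximum of $E$ along the path.

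\smallskip
\noindent{\em Step 2: We have $c<(\epsilon')^2$.}
Suppose not. Then $c>0$ and $p_0,p_1\in\{E<c\}$. We check the hypotheses of Lemma \ref{lem:ML} with $I=(c/2,c+1)$.

For $p=(x,u_1,\ldots,u_{k-1},y)\in E^{-1}(I)$, take the product of $\chi_x$, of the exponential maps of $X$ at $u_1,\ldots,u_{k-1}$ written in orthonormal frames, and of $\chi_y$. Let $\theta_p$ be this map precomposed with a homothety of small ratio. Since $E$ is Lipschitz, the ratio can be chosen independently of $p$ so that $\theta_p$ embeds $\overline U$ into $\{E\le c+2\}\subset P$. Condition (a) holds by Lemma \ref{lem:charts}(i) and the compactness of $X$.

To check (b), take a sequence of such points $p$. After passing to a subsequence, the maps $G_x$ and $G_y$ converge to parametrizations of local limits $S_0$ and $S_1$ of $M$, and the points $u_i$ and their frames converge. The function $\dist_X^2$ is smooth near the compact set where it is at most $(c+2)/k$. Hence the functions $E\circ\theta_p$ converge in $C^2(\overline U)$. Their limit $\phi$ is the energy of broken geodesics from $S_0$ to $S_1$, expressed in local coordinates on $S_0\times X^{k-1}\times S_1$. Moreover, $\phi(0)\ge c/2>0$.

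Assume that $d\phi_0=0$. By the first variation formula, the broken geodesic corresponding to the origin is a smooth geodesic $\gamma$, orthogonal to $S_0$ and $S_1$. It is nonconstant since $\phi(0)>0$. Let $\gamma_s$ be the family in Lemma \ref{lem:index}, and let $w(s)\in U$ be the point corresponding to the vertices $\gamma_s(i/k)$, $0\le i\le k$. Then $w$ is smooth, $w(0)=0$, and
\[
	\phi(w(s))\le\Ecal(\gamma_s),\qquad\text{with equality at $s=0$.}
\]
So the Hessian of $\phi\circ w$ at $0$ is negative definite. Since $d\phi_0=0$, it is the pull-back of the Hessian of $\phi$ by $dw_0$. Thus $dw_0$ is injective, and the Hessian of $\phi$ is negative definite on its image. This proves (b).

By the definition of $c$, the points $p_0$ and $p_1$ are joined in $\{E<c+\eta\}$ for every $\eta>0$. Lemma \ref{lem:ML} then joins them by a path on which the maximum of $E$ is less than $c$. This contradicts the definition of $c$.

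\smallskip
\noindent{\em Step 3: Conclusion.}
By Step 2 there is a path from $p_1$ to $p_0$ on which $E<(\epsilon')^2$. By \eqref{eq:barrier} and \eqref{eq:CS}, the continuous function $p\mapsto\dist_M(x,y)$ omits the value $\epsilon$ along this path. It vanishes at $p_1$, so $\dist_M(x_0,y_0)<\epsilon$. This proves \eqref{eq:goal}.

If $F(x)=F(y)$, then \eqref{eq:goal} and Lemma \ref{lem:charts}(ii) give $x=y$. So $F$ is injective. Cover $X$ by finitely many sets of diameter less than $\epsilon'$. By \eqref{eq:goal}, their preimages are bounded subsets of $M$. Since $M$ is complete, it is compact. This proves (i).

In the situation of (ii), every leaf is compact by (i) and Subsection \ref{ss:lam}. If there were two different leaves, a shortest geodesic between them would be nonconstant, orthogonal to both, and of least energy among the paths joining them. This contradicts Lemma \ref{lem:index}.
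\end{proof}

\begin{proof}[Proof of Theorem \ref{th:proj} and Corollary \ref{co:lam}]
For $X=\CP^N$ and $q=N-n$, the condition $2q<\ell(X)=N$ means that $2n>N$. So both statements follow from Theorem \ref{th:MR} and Chow's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:fol}]
The closure of a relatively compact leaf is a compact union of leaves, and hence it is laminated. By Corollary \ref{co:lam} it is a single compact leaf $Y$. The linear holonomy of the foliation gives a flat connection on the normal bundle of $Y$, so the real first Chern class of this bundle vanishes. But the normal bundle is a quotient of positive rank of the ample bundle $T\CP^N|_Y$, so its determinant is ample. Since $\dim Y\ge1$, this is a contradiction.
\end{proof}


\section{Proof of Theorem \ref{th:pinched}}\label{sec:pinched}

The necessity in Theorem \ref{th:pinched} comes from the following local maximum principle.

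\begin{theorem}\label{th:max}
Let $S$ be an $n$-dimensional complex submanifold of $\C^N$, not necessarily complete.
\begin{itemize}
\item[\rm (i)] If $H_S$ attains a negative maximum on unit vectors, then $N\ge3n$.
\smallskip
\item[\rm (ii)] If $B_S$ attains a negative maximum on pairs of unit vectors, then $N\ge4n-1$.
\end{itemize}
\end{theorem}

\begin{proof}
After a rigid motion, a neighborhood of the point where the maximum is attained is the graph of a holomorphic map $g$, defined near $0\in\C^n$ and with values in $\C^{N-n}$, such that $g(0)=0$ and $dg_0=0$. Put $Q=d^2g_0$; this is the second fundamental form at the origin. For the tangent vectors $v=(a,dg_z(a))$ and $w=(b,dg_z(b))$ over $z$, the vector $\II(v,w)$ is the normal component of $(0,d^2g_z(a,b))$. Hence
\begin{equation}\label{eq:graph}
	|\II(v,w)|\le|d^2g_z(a,b)|.
\end{equation}

\noindent{\em Proof of {\rm (i)}.}
By \eqref{eq:Gauss} there are $\mu>0$ and a unit vector $a_0\in\C^n$ such that $|\II(v,v)|\ge\mu|v|^2$ everywhere and $|Q(a_0,a_0)|=\mu$. Assume that $N<3n$, and consider the analytic set
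\[
	Z=\{(z,a)\colon d^2g_z(a,a)=Q(a_0,a_0)\}.
\]
It is given by $N-n$ equations in $2n$ variables, so its dimension at $(0,a_0)$ is at least $3n-N\ge1$. Hence there is a nonconstant holomorphic map $\tau\mapsto(z(\tau),a(\tau))$ from a disc into $Z$ which sends $0$ to $(0,a_0)$. By \eqref{eq:graph}, the holomorphic map $v(\tau)=(a(\tau),dg_{z(\tau)}(a(\tau)))$ satisfies
\[
	\mu|v(\tau)|^2\le|\II(v(\tau),v(\tau))|\le\mu.
\]
Since $|v(0)|=1$, the maximum principle shows that $v$ is constant. Thus $a(\tau)\equiv a_0$ and $dg_{z(\tau)}(a_0)\equiv0$. It follows that $z(\tau)$ is nonconstant, say $z(\tau)=\tau^j\xi+O(\tau^{j+1})$ with $\xi\ne0$. The coefficient of $\tau^j$ in $dg_{z(\tau)}(a_0)$ gives
\begin{equation}\label{eq:flat}
	Q(\xi,a_0)=0.
\end{equation}

We now vary the extremal vector, as in Berger's work \cite{Berger}. By \eqref{eq:flat}, for all $s\in\C$ we have
\[
	\mu^2|a_0+s\xi|^4\le|Q(a_0+s\xi,a_0+s\xi)|^2=|Q(a_0,a_0)+s^2Q(\xi,\xi)|^2.
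\]
Averaging over the circle $|s|=r$, and using the Cauchy--Schwarz inequality on the left, we get
\[
	\mu^2(1+r^2|\xi|^2)^2\le\mu^2+r^4|Q(\xi,\xi)|^2.
\]
This is false for small $r>0$.

\smallskip
\noindent{\em Proof of {\rm (ii)}.}
Now there are $\mu>0$ and unit vectors $a_0,b_0$ such that $|\II(v,w)|\ge\mu|v||w|$ everywhere and $|Q(a_0,b_0)|=\mu$. Assume that $N<4n-1$. Let $\lambda$ be a complex linear form on $\C^n$ with $\lambda(b_0)=1$. The analytic set
\[
	Z=\{(z,a,b)\colon d^2g_z(a,b)=Q(a_0,b_0),\ \lambda(b)=1\}
\]
has dimension at least $4n-1-N\ge1$ at $(0,a_0,b_0)$. Take a nonconstant holomorphic disc in $Z$ centered at this point. By \eqref{eq:graph}, the corresponding tangent vectors satisfy $|v(\tau)\otimes w(\tau)|\le1$, with equality at $\tau=0$. So $v\otimes w$ is constant. Since $\lambda(b)=1$, both $v$ and $w$ are constant. As before, this gives \eqref{eq:flat} for some $\xi\ne0$, which contradicts $|Q(\xi,a_0)|\ge\mu|\xi|$.
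\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pinched}]
Let $M$ be a complete complex submanifold of $\C^N$ with negatively pinched holomorphic sectional, or bisectional, curvature. Then $M$ has bounded curvature. Choose points $x_j\in M$, and unit vectors at them, along which the curvature in question tends to its supremum. A subsequence gives a local limit $S$ as in Subsection \ref{ss:charts}. Since the parametrizations converge together with their derivatives, the curvature of $S$ nowhere exceeds that supremum and attains it at the center. Theorem \ref{th:max} gives the necessity in (i) and (ii).

For the sufficiency it is enough to treat the least value of $N$. Let $\Sigma$ be a nonhyperelliptic curve of genus $3$, embedded in its Jacobian $\C^3/\Lambda$. Its Gauss map is the canonical embedding, which has no critical points. So $\II$ vanishes nowhere on $\Sigma$, and by compactness the preimage of $\Sigma$ in $\C^3$ is a properly embedded curve with negatively pinched curvature $K$. The product of $n$ copies of this curve is properly embedded in $\C^{3n}$. On a unit vector $v=(v_1,\ldots,v_n)$ it has $H(v)=\sum_iK_i|v_i|^4$, and $1/n\le\sum_i|v_i|^4\le1$. This completes the proof of (i).

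The examples for (ii) are a special case of those in \cite{Mohsen}; in a flat torus they come from a dimension count. Let $A$ be an abelian variety of dimension $N=4n-1$, and put $q=N-n$. Take an ample line bundle on $A$ whose sections generate $2$-jets at every point, and let $s$ be a $q$-tuple of sections. In flat coordinates and a local trivialization, call a $2$-jet of $s$ \emph{bad} if $s=0$ and one of the following holds:
\begin{itemize}
\item $ds$ is not surjective;
\item $ds$ is surjective and $d^2s(v,w)=0$ for some nonzero $v,w\in\ker ds$.
\end{itemize}
At each point, the first kind of bad jets has codimension $q+(n+1)=N+1$, and the second has codimension at least $2q-(2n-2)=N+1$. So a generic $s$ has no bad jet anywhere on $A$. Its zero set is nonempty by ampleness, and is a compact $n$-dimensional submanifold. Since $ds(\II(v,w))=-d^2s(v,w)$, its bisectional curvature is negative. Any component of its preimage in $\C^N$ is as required.
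\end{proof}


\section{Strongly negative curvature forces the codimension to exceed the dimension}\label{sec:onesided}

Yang's first question involves no lower bound on the curvature. Local limits are then unavailable, and the conclusion of Theorem \ref{th:pinched} fails for large $n$. Pointwise linear algebra shows that negative holomorphic sectional curvature needs $N\ge2n$, and negative bisectional curvature needs $N\ge3n-1$. We show that completeness excludes equality. For $n=1$ this is Yang's theorem \cite{Yang2} on curves in $\C^2$.

\begin{theorem}\label{th:onesided}
Let $F\colon M\to\C^N$ be a complete complex submanifold of dimension $n$.
\begin{itemize}
\item[\rm (i)] If the holomorphic sectional curvature of $M$ is bounded above by a negative constant, then $N\ge2n+1$.
\smallskip
\item[\rm (ii)] If the bisectional curvature of $M$ is bounded above by a negative constant, then $N\ge3n$.
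\end{itemize}
There are bounded embedded examples with $N=2n+2$ in case {\rm (i)}, and with $N=3n+2$ in case {\rm (ii)}.
\end{theorem}

Thus one value of $N$ remains undecided in Yang's question.

\begin{problem}
For $n\ge2$, is there a complete $n$-dimensional complex submanifold of $\C^{2n+1}$ whose holomorphic sectional curvature is bounded above by a negative constant?
\end{problem}

By Theorem \ref{th:pinched}, such a submanifold would have unbounded curvature.

\begin{proof}[Proof of Theorem \ref{th:onesided}]
Suppose that the inequality fails. Adding zero coordinates to $F$, we may assume that the codimension $q=N-n$ equals $n$ in case (i) and $2n-1$ in case (ii). Let $Y\subset\mathbb{P}(\mathrm{Sym}^2\C^n)$ consist of the classes of the squares $v\cdot v$ in case (i), and of the products $v\cdot w$ in case (ii). In both cases $Y$ is an irreducible projective variety of dimension $q-1$.

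The linear maps $Q\colon\mathrm{Sym}^2\C^n\to\C^q$ which vanish at some point of $Y$ form an irreducible hypersurface. It is the zero set of an irreducible homogeneous polynomial $\mathcal R$ of some degree $d\ge1$, the Chow form of $Y$; see \cite[Chapter 3]{GKZ}. This hypersurface is invariant under $GL_n\times GL_q$, so the group multiplies $\mathcal R$ by a character:
\begin{equation}\label{eq:character}
	\mathcal R\big(T\circ Q(S\,\cdot\,,S\,\cdot\,)\big)=(\det S)^\alpha(\det T)^\beta\,\mathcal R(Q),\qquad S\in GL_n,\ T\in GL_q.
\end{equation}
Taking scalar matrices shows that the integers $\alpha=2d/n$ and $\beta=d/q$ are positive.

The second fundamental form is a holomorphic section of $\mathrm{Sym}^2T^*M\otimes\mathcal N$, where $\mathcal N=(M\times\C^N)/TM$ carries the quotient metric. The bundle $\det\mathcal N$ is holomorphically and isometrically isomorphic to $K_M=\det T^*M$. By \eqref{eq:character}, $\mathcal R(\II)$ is a holomorphic section of $K_M^{\alpha+\beta}$. Its norm at a point is $|\mathcal R(Q)|$, where $Q$ represents $\II$ in unitary frames.

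We claim that this norm is bounded away from zero. By \eqref{eq:Gauss} there is $\mu>0$ such that $|Q(v,v)|\ge\mu$ in case (i), and $|Q(v,w)|\ge\mu$ in case (ii), at all points and for all unit vectors. Fix $Q_0$ with $\mathcal R(Q_0)\ne0$ and $|Q_0(v,w)|\le|v||w|$. The polynomial $\tau\mapsto\mathcal R(Q+\tau Q_0)$ has degree $d$ and leading coefficient $\mathcal R(Q_0)$, and it has no zeros in $|\tau|<\mu$. Therefore $|\mathcal R(Q)|\ge\mu^d|\mathcal R(Q_0)|$, as claimed.

The elements $\omega\in\Lambda^nTM$ with $\omega^{\alpha+\beta}\mathcal R(\II)=1$ form a finite unramified covering of $M$. Replace $M$ by a component of this covering, which is again complete. Then $\Lambda^nTM$ has a bounded holomorphic section $\omega$ without zeros. Contracting $\omega$ with a suitable form $dF_{i_1}\wedge\cdots\wedge dF_{i_{n-1}}$ gives a bounded holomorphic vector field $V\not\equiv0$ on $M$. (If $n=1$ we take $V=\omega$.)

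Since $M$ is complete, the commuting real vector fields $V$ and $JV$ have flows for all time. So $V$ has a nonconstant integral curve $\gamma\colon\C\to M$. The entire map $(F\circ\gamma)'$ is bounded, hence it is a nonzero constant. Then $(F\circ\gamma)''=0$, and so $\II(\gamma',\gamma')=0$ with $\gamma'\ne0$. This contradicts the curvature assumption and proves (i) and (ii).

The examples are obtained by Yang's device \cite{Yang2}. Let $M$ be a connected complete closed complex hypersurface in $\B_{n+1}$, as constructed in \cite{Globevnik,Alarcon}. For $z=(z_0,\ldots,z_n)$ set
\[
	\Phi_1(z)=(z,z_0^2,\ldots,z_n^2)\in\C^{2n+2},\qquad\Phi_2(z)=(z,z*z)\in\C^{3n+2}.
\]
Here $a*b\in\C^{2n+1}$ is the coefficient vector of the product of the polynomials $\sum a_it^i$ and $\sum b_it^i$. For $a,b\ne0$ the vectors $d^2\Phi_1(a,a)$ and $d^2\Phi_2(a,b)$ are nonzero and their first $n+1$ coordinates vanish, so they are not tangent to the images. By compactness of $\overline\B_{n+1}$, the holomorphic sectional curvature of $\Phi_1(\B_{n+1})$ and the bisectional curvature of $\Phi_2(\B_{n+1})$ have negative upper bounds. By \eqref{eq:Gauss} these bounds pass to $\Phi_1(M)$ and $\Phi_2(M)$. Both are bounded and embedded, and they are complete since $\Phi_1$ and $\Phi_2$ do not decrease lengths.
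\end{proof}


\begin{thebibliography}{99}

\bibitem{Alarcon} A.~Alarc\'on, Complete complex hypersurfaces in the ball come in foliations, \emph{J. Differential Geom.} 121 (2022).

\bibitem{Survey} A.~Alarc\'on, The Yang problem for complete bounded complex submanifolds: a survey, arXiv:2212.08521.

\bibitem{AL} A.~Alarc\'on and F.~J. L\'opez, Complete bounded embedded complex curves in $\C^2$, \emph{J. Eur. Math. Soc.} 18 (2016), 1675--1705.

\bibitem{Berger} M.~Berger, Pincement riemannien et pincement holomorphe, \emph{Ann. Scuola Norm. Sup. Pisa} 14 (1960), 151--159.

\bibitem{Brinkschulte} J.~Brinkschulte, Nonexistence of higher codimensional Levi-flat CR manifolds in symmetric spaces, \emph{J. Reine Angew. Math.} 604 (2007), 215--233.

\bibitem{CLS} C.~Camacho, A.~Lins Neto, and P.~Sad, Minimal sets of foliations on complex projective spaces, \emph{Publ. Math. IH\'ES} 68 (1988), 187--203.

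\bibitem{CaoShaw} J.~Cao and M.-C. Shaw, The $\bar\partial$-Cauchy problem and nonexistence of Lipschitz Levi-flat hypersurfaces in $\CP^n$ with $n\ge3$, \emph{Math. Z.} 256 (2007), 175--192.

\bibitem{FMR} F.~Fang, S.~Mendon\c ca, and X.~Rong, A connectedness principle in the geometry of positive curvature, \emph{Comm. Anal. Geom.} 13 (2005), 671--695.

\bibitem{FG} G.~Fang and N.~Ghoussoub, Second-order information on Palais--Smale sequences in the mountain pass theorem, \emph{Manuscripta Math.} 75 (1992), 81--95.

\bibitem{Frankel} T.~Frankel, Manifolds with positive curvature, \emph{Pacific J. Math.} 11 (1961), 165--174.

\bibitem{FH} W.~Fulton and J.~Hansen, A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings, \emph{Ann. of Math.} 110 (1979), 159--166.

\bibitem{GKZ} I.~M. Gelfand, M.~M. Kapranov, and A.~V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, Boston, 1994.

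\bibitem{Globevnik} J.~Globevnik, A complete complex hypersurface in the ball of $\C^N$, \emph{Ann. of Math.} 182 (2015), 1067--1091.

\bibitem{Jones} P.~W. Jones, A complete bounded complex submanifold of $\C^3$, \emph{Proc. Amer. Math. Soc.} 76 (1979), 305--306.

\bibitem{Kaufmann} L.~Kaufmann, Self-intersection of foliation cycles on complex manifolds, \emph{Internat. J. Math.} 28 (2017).

\bibitem{KW} M.~Kim and J.~Wolfson, Theorems of Barth--Lefschetz type on K\"ahler manifolds of non-negative bisectional curvature, \emph{Forum Math.} 15 (2003), 261--273.

\bibitem{Kobayashi} S.~Kobayashi, On compact K\"ahler manifolds with positive definite Ricci tensor, \emph{Ann. of Math.} 74 (1961), 570--574.

\bibitem{LinsNeto} A.~Lins Neto, A note on projective Levi flats and minimal sets of algebraic foliations, \emph{Ann. Inst. Fourier} 49 (1999), 1369--1385.

\bibitem{Mohsen} J.-P. Mohsen, Construction of negatively curved complete intersections, \emph{Duke Math. J.} 171 (2022), 1843--1878.

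\bibitem{NiWolfson} L.~Ni and J.~Wolfson, The Lefschetz theorem for CR submanifolds and the nonexistence of real analytic Levi flat submanifolds, \emph{Comm. Anal. Geom.} 11 (2003), 553--564.

\bibitem{Omori} H.~Omori, Isometric immersions of Riemannian manifolds, \emph{J. Math. Soc. Japan} 19 (1967), 205--214.

\bibitem{SW} R.~Schoen and J.~Wolfson, Theorems of Barth--Lefschetz type and Morse theory on the space of paths, \emph{Math. Z.} 229 (1998), 77--89.

\bibitem{Shiga} K.~Shiga, A remark on a complete curve in complex Euclidean space, Faculty of General Education, Gifu University, 1977.

\bibitem{Siu} Y.-T. Siu, Nonexistence of smooth Levi-flat hypersurfaces in complex projective spaces of dimension $\ge3$, \emph{Ann. of Math.} 151 (2000), 1217--1243.

\bibitem{Yang1} P.~Yang, Curvature of complex submanifolds of $\C^n$, in \emph{Several complex variables}, Proc. Sympos. Pure Math. 30, Part 2, Amer. Math. Soc., 1977, 135--137.

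\bibitem{Yang2} P.~Yang, Curvatures of complex submanifolds of $\C^n$, \emph{J. Differential Geom.} 12 (1977), 499--511.

\end{thebibliography}

\end{document}
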